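# Contractibility of stability spaces of del Pezzo surfaces via the width of a point

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the whole space $\operatorname{Stab}X$ of Bridgeland stability conditions on a complex del Pezzo surface $X$ is contractible. The same holds for every rational surface with a smooth anticanonical curve that meets all curves, and there are such surfaces of every Picard number. We filter $\operatorname{Stab}X$ by the largest phase gap in the Harder–Narasimhan filtration of one skyscraper sheaf. Restriction to the anticanonical curve shows that this gap comes from a semiorthogonal decomposition, along which it can be closed.

*Key words:* stability conditions, contractibility, del Pezzo surfaces, semiorthogonal decompositions

## 1. Introduction

### 1.1. Topology of stability spaces

The stability conditions on a smooth projective variety $X$ form a complex manifold $\operatorname{Stab}X$ [B1], which was long expected to be contractible. This is true for curves [B1, M, O]. In dimension at least three the space can be disconnected [N], and its components can have nontrivial homotopy groups [MW].

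For surfaces the question is open. The *geometric* locus, where all skyscraper sheaves are stable, is always contractible, by Dell [D] and Rekuski [R]. The whole space is contractible when the Albanese map is finite [FLZ, R]. Dutta–Vilches [DV] proved the same for certain fibrations over curves of positive genus, including $\mathbb P^1$-bundles. The component containing the geometric locus is contractible for K3 surfaces of Picard number one [BB], and the case of all K3 surfaces has been announced in [FLL].

Among rational surfaces, Li [L1] showed that this component is contractible for $\mathbb P^2$. To our knowledge, the homotopy type of the whole space has not appeared in the literature for any rational surface.

### 1.2. Width of a point

The *width* of a skyscraper sheaf is the function
$$w(\sigma)=\phi^+_\sigma(\mathcal O_x)-\phi^-_\sigma(\mathcal O_x).$$
The method of contracting a stability space by decreasing a maximal phase gap is used by Bayer–Bridgeland [BB], for $w$ on K3 surfaces, and by Qiu [Q], for the global dimension function on topological Fukaya categories.

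The difficulty is to close the gap before some object becomes massless. We control this by restricting to an anticanonical curve, as Pirozhkov [P] and Borisov–Kemboi [BK] did for admissible subcategories. The new point is that truncations of $\mathcal O_x$ with respect to arbitrary t-structures are automatically semiorthogonal.

### 1.3. Rational surfaces with an anticanonical curve

Call $(X,C)$ a *good pair* if $X$ is a smooth projective complex rational surface and $C\in|-K_X|$ is a smooth connected curve that meets every curve on $X$. Every del Pezzo surface underlies a good pair. So does the blow-up of $\mathbb P^2$ at any number of very general points of a smooth cubic.

**Theorem 1.** *Let $(X,C)$ be a good pair and $x\in C$ a very general point.*

- *Every nontrivial truncation triangle of $\mathcal O_x$ is semiorthogonal and has one of three explicit forms (Propositions 3.2 and 3.3).*
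- *For $n\ge1$, the inclusion $\{w<n\}\subset\{w<n+1\}$ is a homotopy equivalence (Proposition 5.1).*
- *$\operatorname{Stab}X$ is contractible (Theorem 5.5).*

## 2. Preliminaries

### 2.1. Conventions

Fix a good pair $(X,C)$, with inclusion $i\colon C\to X$. Every Zariski neighbourhood of $C$ has finite complement. Contracting a $(-1)$-curve gives another good pair.

Fix $x\in C$ such that no $\mathcal O_C(mx)$ with $m>0$ extends to $X$. This excludes only countably many points, and it implies that no curve meets $C$ only at $x$. The letter $y$ always denotes a point of $C$.

The category $\mathcal D=\mathcal D(X)=D^b(\operatorname{coh}X)$ has a full exceptional collection, so $K_0(\mathcal D)$ is the numerical Grothendieck group. We write $S$ for the Serre functor and $E|_C=Li^*E$.

Objects of $\mathcal D(C)$ are sums of shifted sheaves. Those with endomorphism ring $\mathbb C$ are the shifted stable sheaves. We write $\phi_C$ for their standard phase, with $\phi_C(\mathcal O_y)=1$. Autoequivalences of $\mathcal D(C)$ preserve the order of these phases.

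Stability conditions $\sigma=(Z,\mathcal P)$ satisfy the support property: $\|E\|\le\kappa|Z(E)|$ for all semistable $E$. We call $\kappa$ a *support constant*. We write $m(E)$ for the mass, abbreviate Harder–Narasimhan to HN, and put $\phi^\pm(0)=\mp\infty$. We use the following standard facts.

- **(S1)** The map $\sigma\mapsto Z$ is a local homeomorphism. A path of stability conditions converges if its central charges converge and its support constants are bounded [B1, Ba].
- **(S2)** The functions $\phi^\pm(E)$ are continuous, uniformly in $E$. Two stability conditions in one component have comparable masses [B1, §8]. Mass is subadditive in triangles [I, Prop. 3.3].
- **(S3)** Call a set of objects *bounded* if its members are iterated extensions, of bounded length, of objects from one finite list. Examples are $\{\mathcal O_q\}_{q\in X}$ and its images under exact functors. The stable factors of the members of a bounded set have finitely many phases and classes. For all $\tau$ near $\sigma$, their filtrations by $\tau$-stable factors refine their $\sigma$-HN filtrations. These factors are $\sigma$-semistable, with classes in a finite set [B2, §9].

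The duality $E^\vee=R\mathcal Hom(E,\mathcal O_X)[2]$ fixes every $\mathcal O_q$. It acts on $\operatorname{Stab}X$ by $\mathcal P^\vee(\phi)=\mathcal P(-\phi)^\vee$ and $Z^\vee(E)=\overline{Z(E^\vee)}$. The word "dually" refers to this action, followed by a shift if necessary.

### 2.2. Leaves

A *leaf* is a connected component of a level set of $\sigma\mapsto\operatorname{Im}Z$. Let $\Theta(\sigma)$ be the set of real linear forms $\theta$ such that, for some $\kappa\ge 0$,
$$\theta\le\kappa\operatorname{Im}Z\ \text{ on }\mathcal P[\tfrac12,1],\qquad \theta\ge-\kappa\operatorname{Im}Z\ \text{ on }\mathcal P(0,\tfrac12].$$
Parts (1) and (3) below are due to Li [L2]. We include a proof because we also need (2).

**Lemma 2.1.**

1. *The categories $\mathcal P(0,1]$, $\mathcal P(0,1)$ and $\mathcal P(1)$ are constant on each leaf.*
2. *If $\theta\in\Theta(\sigma)$, the ray $Z+s\theta$, $s\ge0$, lifts to a path starting at $\sigma$.*
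3. *$\operatorname{Re}Z$ identifies each leaf with a convex open set.*

*Proof.* (1) By (S3), the conditions $\phi^+(E)=1$ and $\phi^-(E)=1$ are open and closed on a leaf.

(2) Let $\sigma_s$ be the lift, where it exists, and let $E\in\mathcal P(0,1]$ be $\sigma_s$-semistable. Write $0\to E'\to E\to E''\to0$ with $E'\in\mathcal P(\frac12,1]$ and $E''\in\mathcal P(0,\frac12]$. Then
$$m_\sigma(E)\le\operatorname{Im}Z(E)+\operatorname{Re}Z(E'')-\operatorname{Re}Z(E')\le(1+s\kappa)\operatorname{Im}Z(E)+\operatorname{Re}Z_s(E'')-\operatorname{Re}Z_s(E').$$
Semistability gives $\operatorname{Re}Z_s(E')\ge0$ or $\operatorname{Re}Z_s(E'')\le0$. In both cases $m_\sigma(E)\le(2+s\kappa)|Z_s(E)|$. Since $m_\sigma(E)$ bounds $\|E\|$ up to a constant, (S1) applies.

(3) The support property bounds $|\theta|$ by a multiple of $\operatorname{Im}Z$ on $\mathcal P[\frac14,\frac34]$. Hence $\Theta$ is locally constant, and so constant, on the leaf. It therefore contains the real part of every central charge on the leaf.

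Given $\sigma'$ in the leaf, apply (2) to $\operatorname{Re}(Z'+\eta(Z'-Z))$ for small $\eta>0$, and rescale real parts. This lifts the segment from $Z$ to $Z'$. The endpoint of the lift depends continuously on $\sigma'$ and equals $\sigma'$ when $\sigma'=\sigma$. By connectedness it always equals $\sigma'$. ∎

For fixed $E\in\mathcal P(0,1)$ and $t\in(0,1)$, the conditions $\phi^+(E)<t$, $\phi^-(E)>t$ and "$E$ is stable" are given on a leaf by linear inequalities in $(\operatorname{Re}Z,\cot\pi t)$. They are therefore convex.

Call $\sigma$ *generic* if semistable objects of the same non-integral phase have proportional classes. Generic points are dense in every leaf, since only countably many hyperplanes must be avoided.

**Lemma 2.2.** *Let $U\subset U'$ be open subsets of $\operatorname{Stab}X$ that meet each leaf in convex sets. If every leaf meeting $U'$ meets $U$, the inclusion is a homotopy equivalence. The same holds with leaves replaced by orbits of the rotation action of $\mathbb R$.*

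*Proof.* Near any point of $U'$, a single real form $\theta$ has the property that the lift of $Z+s\theta$, $0\le s\le1$, ends in $U$. Patch these forms by a partition of unity. The resulting straight-line homotopy stays in $U'$, preserves $U$ and ends in $U$. The proof for rotations is the same. ∎

### 2.3. Gluing

For a semiorthogonal decomposition $\mathcal D=\langle\mathcal D_1,\mathcal D_2\rangle$, write $E_2\to E\to E_1$ for the projection triangle. A heart $\mathcal H$ is *glued* if both projections preserve it and $\operatorname{Hom}^{\le0}(\mathcal H_1,\mathcal H_2)=0$, where $\mathcal H_j=\mathcal H\cap\mathcal D_j$. The $\mathcal H_j$ are then Serre subcategories.

If $\mathcal P(t,t+1]$ is glued, then $\sigma$ restricts to stability conditions $\sigma_j$ with $\mathcal P_j(\phi)=\mathcal P(\phi)\cap\mathcal D_j$ [CP, Prop. 2.2]. We need the following estimate; compare [CP, Thm. 3.6] and [DV, Prop. 2.11].

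**Lemma 2.3.** *Suppose that $\mathcal P(t,t+1]$ is glued and that $\operatorname{Hom}(\mathcal P_1(>t-\gamma),\mathcal P_2(\le t+\gamma))=0$ for some $\gamma\in(0,\frac12)$. Then $\sigma$ has a support constant depending only on $\gamma$ and on those of $\sigma_1,\sigma_2$.*

*Proof.* We may take $t=0$. Let $E\in\mathcal P(0,1]$ be semistable. Let $A_1\subset E_1$ be the part of phases $>1-\gamma$, and let $A_2\subset E_2$ be the part of phases $>\gamma$.

Since $\operatorname{Ext}^1(A_1,E_2/A_2)=0$, there is a subobject $E'\subset E$ that is an extension of $A_1$ by $A_2$. The quotient $E''=E/E'$ is an extension of $E_1/A_1$ by $E_2/A_2$. Thus $E'\in\mathcal P(\gamma,1]$ and $E''\in\mathcal P(0,1-\gamma]$. The support constants of $\sigma_1,\sigma_2$ then bound $\|E\|$ by a multiple of $|Z(E')|+|Z(E'')|$.

By semistability, $Z(E')$ has phase at most $\frac12$ or $Z(E'')$ has phase at least $\frac12$. So one of them has modulus at most $\operatorname{Im}Z(E)/\sin\pi\gamma$. Their sum is $Z(E)$, which bounds the other. ∎

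## 3. Truncations of skyscraper sheaves

### 3.1. Cuts

A *cut* of $\mathcal O_q$ is a triangle $L\to\mathcal O_q\to R$ with $\operatorname{Hom}^{\le0}(L,R)=0$. It is *proper* if $L$ and $R$ are nonzero. If $L\ne0$, the first arrow is nonzero, since otherwise $L[1]$ is a summand of $R$.

**Lemma 3.1.** *Let $L\to\mathcal O_q\to R$ be a cut.*

1. *If it is proper, then $L$ has infinite support.*
2. *Suppose that $\dim\operatorname{supp}L\le1$ and that all but finitely many stalks of $L$ have cohomology in at most one degree. Then near any $q'\ne q$, the object $L$ is zero or a shift of a pure one-dimensional sheaf.*
3. *Let $L'\to\mathcal O_q\to R'$ be another cut, with $\operatorname{Hom}^{\le0}(L,R')=0$. If $L$ and $L'$ are line bundles on smooth rational curves, the induced map $L\to L'$ is an isomorphism.*

*Proof.* (1) Suppose the support is finite. Away from $q$ we have $L\cong R[-1]$, so both objects are supported at $q$. Let $a$ be the top degree of $L$ and $b$ the bottom degree of $R$. Then $\operatorname{Hom}^{b-a}(L,R)\neq0$, so $b>a$. All connecting maps $H^{j-1}(R)\to H^j(L)$ therefore vanish. As $\mathcal O_q$ is simple, $L$ or $R$ is zero.

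(2) The complex $\mathcal F=R\mathcal Hom(L,R[-1])$ has no hypercohomology in degrees $\le0$, and its negative cohomology sheaves have finite length. So these sheaves vanish and $H^0(\mathcal F)$ has no sections. Hence $\operatorname{Hom}^{\le0}(\mathcal O_{q'},\mathcal F)=0$.

Near $q'$ we have $\mathcal F=R\mathcal End(L)$. If the minimal free complex of $L$ at $q'$ has length $d$, then $\operatorname{Hom}^{2-d}(\mathcal O_{q'},\mathcal F)\ne0$. So $d\le1$, which gives the claim.

(3) The map is nonzero, so the curves coincide and $\deg L\le\deg L'$. Also $R'[-1]=L'(-q)$ receives no map from $L$, so the degrees are equal. ∎

To a cut of $\mathcal O_y$, with $y\in C$, we attach the object
$$V=\operatorname{Cone}(L|_C\to\mathcal O_y)\in\mathcal D(C).$$

**Proposition 3.2.** *For a cut of $\mathcal O_y$, one of the following holds.*

- *$V$ is a shifted stable sheaf and $\operatorname{Hom}^\bullet(L,R)=0$.*
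- *$V=0$, $L=\mathcal O_\Gamma(k)$ and $R=\mathcal O_\Gamma(k-1)[1]$ for a $(-1)$-curve $\Gamma\ni y$.*

*The second case does not occur for $y=x$.*

*Proof.* The triangle $L\to i_*(L|_C)\to SL[-1]$ and the octahedral axiom give a triangle
$$R\to i_*V\to SL.\tag{3.1}$$
Its second arrow is adjoint to $V\to L|_C[1]=i^!SL$. That arrow and $L\to\mathcal O_y$ give a commutative square
$$\begin{array}{ccc}\operatorname{Hom}_C^\bullet(\mathcal O_y,V)&\to&\operatorname{Hom}^\bullet(\mathcal O_y,SL)\\ \downarrow&&\downarrow\\ \operatorname{Hom}^\bullet(L,i_*V)&\to&\operatorname{Hom}^\bullet(L,SL).\end{array}$$
Put $H=\operatorname{Hom}^\bullet(L,R)$. The rows have fibres $\operatorname{Hom}_C^\bullet(\mathcal O_y,\mathcal O_y)$ and $H$. The columns have fibres $\operatorname{Hom}^\bullet_C(V,V)$ and $H^*$. The $3\times3$ lemma gives triangles
$$\Xi\to\operatorname{Hom}^\bullet_C(\mathcal O_y,\mathcal O_y)\to H,\qquad \Xi\to\operatorname{Hom}_C^\bullet(V,V)\to H^*.$$

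Since $H$ lies in degrees $\ge1$, the complex $\Xi$ lies in degrees $\ge0$ and $H^0(\Xi)=\mathbb C$. Therefore $\operatorname{Hom}^{-j}(V,V)=\operatorname{Hom}^j(L,R)^*$ for $j\ge2$, and there is an exact sequence
$$0\to\operatorname{Hom}^{-1}(V,V)\to\operatorname{Hom}^1(L,R)^*\to\mathbb C\to\operatorname{End}V\to0.$$
So $V$ is zero or a shifted stable sheaf, and in both cases it has no negative self-extensions. It follows that $H=0$ if $V\ne0$, and $H=\mathbb C[-1]$ if $V=0$.

Let $V=0$, so that $L|_C=\mathcal O_y$. Near $C$, the object $L$ is a line bundle on a curve $\Gamma$ with $\Gamma\cdot C=1$. By Lemma 3.1(2), $L$ is a pure sheaf. Now
$$-\Gamma^2=\chi(L,L)=-\chi(L,R)=1,$$
so $\Gamma$ is a $(-1)$-curve by adjunction. ∎

### 3.2. Cuts of the general point

For a cut of $\mathcal O_x$, put $v=\phi_C(V)$. Then $v=1$ if $L=0$, and $v=3$ if $R=0$.

**Proposition 3.3.** *A proper cut of $\mathcal O_x$ has exactly one of the following types.*

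- **(a)** *$L|_C$ is a vector bundle, and $1<v<2$.*
- **(b)** *$R^\vee|_C$ is a vector bundle, and $2<v<3$.*
- **(c)** *$L$ is a line bundle on a smooth rational curve $\Gamma$ with $\Gamma^2=0$, and $v=2$.*

*Duality exchanges (a) and (b) and preserves (c). In types (b) and (c), $L|_C$ lies in degrees $\le0$ and has torsion $H^0$.*

*Proof.* Write $V=U[k]$ with $U$ a stable sheaf. If $U=\mathcal O_x$, then $\operatorname{supp}L$ meets $C$ at most in $x$. The support is then finite, contradicting Lemma 3.1(1). So $U\neq\mathcal O_x$.

If $\mathcal O_x\to V$ is nonzero, then $U$ is a bundle and $k=1$. The nonsplit extension $L|_C$ of $\mathcal O_x$ by $U$ is a bundle, and we are in type (a). Otherwise
$$L|_C=\mathcal O_x\oplus U[k-1].$$

Suppose $U=\mathcal O_{x'}$. Near $x$ we have $L\cong\mathcal O_\Gamma$ for a curve $\Gamma$ transverse to $C$. By the choice of $x$, this curve also passes through $x'$. This forces $k=1$ and $\Gamma\cdot C=2$. By Lemma 3.1(2), $L$ is a pure sheaf, and $-\Gamma^2=\chi(L,L)=\chi(L,\mathcal O_x)=0$. This is type (c).

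Suppose $U$ is a bundle of rank $r$. Then $L$ is a shifted bundle near $C\setminus\{x\}$, so the locus where it fails to be one contains no curve. The minimal free complex of $L$ at $x$ has one generator in each of the degrees $-1$ and $0$, and $r$ further generators in degree $1-k$.

- If $k\ne1,2$, then $d^2=0$ makes the part in degrees $-1,0$ a direct summand. It is supported on a curve, which is impossible.
- If $k=1$, then locally $L$ is the cokernel of a column $(g_1,\dots,g_\mu,0,\dots,0)$, where the $g_j$ minimally generate an ideal. We have $\mu\ge2$, since otherwise the ideal defines a curve. An endomorphism of $L$ lifts to a matrix that sends this column to a multiple of itself. By minimality, it acts by a scalar on the span of the first $\mu$ basis vectors of the fibre. So $\operatorname{End}L\to\operatorname{Hom}(L,\mathcal O_x)$ is not surjective, contradicting $\operatorname{Hom}(L,R)=0$.
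- If $k=2$, then $R^\vee$ is generically a bundle in degree $0$. By the cases already treated, the dual cut has type (a). This is type (b). ∎

### 3.3. Comparing different points

The next lemma is in the spirit of [FLZ, Prop. 2.9].

**Lemma 3.4.** *Let $B$ be a smooth projective curve and $F\colon\mathcal D(B)\to\mathcal D$ an exact functor such that $\{F(\mathcal O_b)\}_{b\in B}$ is bounded. Suppose that for one $b$ there is a triangle $M\to F(\mathcal O_b)\to R$ with*
$$0\ne M\in\mathcal P(\nu),\qquad R\in\mathcal P(\le\nu),\qquad \operatorname{Hom}^1(M,R)=0.$$
*Then $\phi^+(F(\mathcal O_{b'}))\ge\nu$ for all $b'\in B$.*

*Proof.* Otherwise $F(\mathcal O_{b'})\in\mathcal P(\le t)$ for some $t\in(\nu-1,\nu)$. Put $\lambda(E)=\operatorname{Im}(e^{-\pi\mathbf it}Z(H^0_tE))$, where cohomology is taken in the heart $\mathcal P(t,t+1]$. This function is nonnegative and subadditive in triangles.

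Since $\operatorname{Hom}^1(M,R)=0$, the object $H^0_tF(\mathcal O_{nb})$ contains an $n$-fold self-extension of $M$. Hence $\lambda(F(\mathcal O_{nb}))\ge n\lambda(M)$, which tends to infinity.

On the other hand, $nb\sim(n-g)b'+A$ with $A$ effective of degree $g=g(B)$. As $\lambda(F(\mathcal O_{b'}))=0$, the numbers $\lambda(F(\mathcal O_B(nb)))$ are bounded. So are the numbers $\lambda(F(\mathcal O_{nb}))$, a contradiction. ∎

**Corollary 3.5.** *If all $\mathcal O_y$ with $y\in C$ are stable of one phase, then $\sigma$ is geometric.*

*Proof.* Normalize the phase to $1$ and let $q\notin C$. Take the cut of $\mathcal O_q$ with $L\in\mathcal P(>1)$ and $R\in\mathcal P(\le1)$. We have
$$\operatorname{Hom}^j(L,\mathcal O_y)=\operatorname{Hom}^{1-j}(\mathcal O_y,R)^*.$$
This vanishes for $j\ne1$, and for $j=1$ it vanishes at all but finitely many $y$. Hence $L|_C=0$, and the cut is not proper by Lemma 3.1(1).

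Together with the dual statement, this puts $\mathcal O_q$ in $\mathcal P(>1)$, $\mathcal P(1)$ or $\mathcal P(<1)$. Lemma 3.4 and its dual, applied to a smooth curve through $q$, leave only $\mathcal P(1)$.

A stable factor $A$ of $\mathcal O_q$ that is not some $\mathcal O_y$ has $\operatorname{Hom}^j(A,\mathcal O_y)=0$ for $j\ne1$ and all $y$. So $A|_C[-1]$ is a bundle. The ranks of the factors add up to zero, so this bundle is zero. All factors therefore have finite support, and their classes are positive multiples of $[\mathcal O_q]$. Hence there is only one factor. ∎

## 4. Adapted decompositions

### 4.1. Floor and ceiling

We consider decompositions $\mathcal D=\langle\mathcal D_1,\mathcal D_2\rangle$ in which $\mathcal D_2$ is generated by an exceptional collection. For $N\in\mathcal D(C)$, write $L(N)\to i_*N\to R(N)$ for the projection triangle. Put $L_y=L(\mathcal O_y)$ and $R_y=R(\mathcal O_y)$.

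By Addington [A, Prop. 2.1], see also [P, §3], the functor
$$TN=\operatorname{Cone}(L(N)|_C\to N)$$
is an autoequivalence of $\mathcal D(C)$. Put $\widehat E=T^{-1}(E|_C)$. As in (3.1), there is a triangle $R(N)\to i_*TN\to SL(N)$. For $E_j\in\mathcal D_j$, this triangle and the vanishing $\operatorname{Hom}^\bullet(E_1,SE_2)=0$ give
$$\begin{aligned}\operatorname{Hom}^j(\widehat E_1,N)&=\operatorname{Hom}^j(E_1,R(N)),\\ \operatorname{Hom}^j(\widehat E_2,N)&=\operatorname{Hom}^{-j}(L(N),E_2)^*,\\ \operatorname{Hom}^j(\widehat E_1,\widehat E_2)&=\operatorname{Hom}^j(E_1,E_2).\end{aligned}\tag{4.1}$$

**Lemma 4.1.** *Let $(\mathcal U,\mathcal V)$ be a bounded t-structure, with $\operatorname{Hom}(\mathcal U,\mathcal V)=0$ and heart $\mathcal H=\mathcal U\cap\mathcal V[1]$. Suppose that $L_x\in\mathcal U$, and that $L_y\in\mathcal U[-1]$ and $R_y\in\mathcal V$ for all $y$. Then $\mathcal H$ is glued.*

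*Proof.* Let $E,F\in\mathcal H$. Apply (4.1) with $N=\mathcal O_y$. It shows that $\widehat E_1$ lies in degrees $\le-1$. It also shows that $\widehat F_2$ lies in degrees $\ge-1$, with $H^{-1}$ torsion-free and zero at $x$. So $\widehat F_2$ lies in degrees $\ge0$, and $\operatorname{Hom}^{\le0}(E_1,F_2)=0$.

For $j<0$, any pair of maps $E_1\to F_1[j]$ and $E_2\to F_2[j]$ therefore comes from a map $E\to F[j]$, and so vanishes. Hence $\operatorname{Hom}^{<0}$ vanishes on each of the pairs $(E_2,F)$, $(E,F_2)$ and $(E,F_1)$. Letting $E$ and $F$ vary gives $E_2\in\mathcal H$ and $E_1\in\mathcal V[1]$. Finally $E_1=\operatorname{Cone}(E_2\to E)\in\mathcal U$. ∎

Given $\sigma$, define the *floor* and the *ceiling* of a decomposition by
$$f=\max_y\phi^+(R_y),\qquad c=\min\{\phi^-(L_x),\ \min_y\phi^-(L_y)+1\}.$$
The decomposition is *adapted* if $f<c$. It is *tight* if, in addition, $\phi^-(L_x)<\phi^-(L_y)+1$ for all $y$.

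For an adapted decomposition, $\mathcal P(t,t+1]$ is glued whenever $f\le t<c$. In particular $\sigma$ restricts to $\mathcal D_1$ and $\mathcal D_2$.

**Lemma 4.2.** *Suppose the decomposition is adapted to $\sigma$. Any path $(\sigma_{1,s},\sigma_{2,s})$ that starts at the restrictions of $\sigma$ and satisfies $f<c$ throughout is the restriction of a path $\sigma_s$ starting at $\sigma$.*

*Proof.* Lift the path $Z_{1,s}\oplus Z_{2,s}$. Having the prescribed restrictions is an open condition, because adaptedness is open and restriction is continuous.

Near a limit time, choose $t$ and $\gamma<\frac12$ with $f<t-\gamma<t<c$. The hearts at $t-\gamma$ and at $t$ are both glued, so Lemma 2.3 applies. By (S1) the limit exists, and by (S2) it has the prescribed restrictions. ∎

### 4.2. Enlarging a decomposition

Fix an adapted decomposition. By (4.1), $\widehat E$ lies in degrees $\le0$ for every $E\in\mathcal P_1(>f-1)$.

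Suppose $\phi^+(R_y)=f$. A *head at $y$* is a nonzero subobject $M\in\mathcal P(f)$ of the top HN factor of $R_y$ such that $R'=\operatorname{Cone}(M\to R_y)$ satisfies $\operatorname{Hom}(M,R')=0$. The whole top factor is a head. So is its largest subobject filtered by copies of a given stable subobject.

A head gives a cut $L'\to\mathcal O_y\to R'$, where $L'$ is an extension of $M$ by $L_y$. Write $V'$ for the object attached to this cut. Then $\operatorname{Hom}^\bullet(L',R')=\operatorname{Hom}^\bullet(M,R')$, and there is a triangle
$$\widehat M\to\mathcal O_y\to T^{-1}V'.\tag{4.2}$$
Proposition 3.2 and Lemma 3.4, applied to the functor $R(-)$, give
$$V'\ne0\ \Longrightarrow\ \operatorname{Hom}^\bullet(M,R')=0\ \text{ and }\ \phi^+(R_{y'})=f\text{ for all }y'\in C.\tag{4.3}$$

**Lemma 4.3.** *Suppose $f>\phi^+(R_x)$. For the points $y$ with $\phi^+(R_y)=f$, the top factors $G_y$ of $R_y$ are stable, exceptional and mutually orthogonal. Adding them to $\mathcal D_2$ keeps $L_x$, and gives floor $<f$ and ceiling $\ge f$.*

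*Proof.* By (4.3), every head at such a $y$ has $V'=0$. So $L'=\mathcal O_\Gamma(k)$ and $\widehat M=\mathcal O_y$. By Lemma 3.1(3), every head equals $G_y$. As $\mathcal O_y$ has primitive class, $G_y$ is stable.

Put $K_y=R'=\mathcal O_\Gamma(k-1)[1]$, which lies in $\mathcal P_1(<f)$. Since $S\mathcal O_\Gamma(k)=K_y[1]\in\mathcal D_1$, we have $\mathcal O_\Gamma(k)\in{}^\perp\mathcal D_2$. Thus $G_y$ is the mutation of $\mathcal O_\Gamma(k)$ through $\mathcal D_2$, and it is exceptional.

By (4.1), $\operatorname{Hom}^\bullet(G_y,R_{y'})=0$ for $y'\ne y$. If $y'$ is another of the given points, with curve $\Gamma'$, then
$$\Gamma\cdot\Gamma'=\dim\operatorname{Hom}(G_y,K_{y'})=0.$$
So the curves are disjoint and $\operatorname{Hom}^\bullet(G_y,K_{y'})=0$. Hence $\operatorname{Hom}^\bullet(G_y,G_{y'})=0$. In particular there are finitely many $G_y$.

The projections of points change only at the given $y$. There $L_y$ is extended by $G_y\oplus G_y[-1]$, and $R_y$ becomes a nonsplit extension of $G_y$ by $K_y$. This extension lies in $\mathcal P(<f)$ because $G_y$ is stable. ∎

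Suppose we start from $\mathcal D_2=0$ and use only Lemma 4.3. Each new $\mathcal O_\Gamma(k)$ lies in ${}^\perp\mathcal D_2$, so $\Gamma$ is disjoint from the earlier curves. Hence $G_y=\mathcal O_\Gamma(k)$ is the top HN factor of $\mathcal O_y$ itself.

Let $\pi\colon X\to Y$ contract these curves, and let $\mathcal N$ be a line bundle whose degree on each curve is the corresponding $k$. Orlov's blow-up formula gives an equivalence
$$L\pi^*(-)\otimes\mathcal N\colon\mathcal D(Y)\xrightarrow{\sim}\mathcal D_1,\qquad \mathcal O_{\pi(y)}\mapsto R_y.\tag{4.4}$$

Call an HN factor $M$ of $\mathcal O_x$ *wide* if $\chi(M,M)\le0$.

**Lemma 4.4.** *Suppose that $\sigma$ is generic and $f=\phi^+(R_x)\notin\mathbb Z$. Let $M$ be the top factor of $R_x$. Put $v=\phi_C(T\mathcal O_x)$ and $v'=\phi_C(V')$.*

1. *If $M$ is wide, then $v'\ge v+1$, the object $\widehat M$ has a nonzero summand supported at $x$, and $H^0(\widehat E)$ is torsion for all $E\in\mathcal P_1(f)$.*
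2. *Otherwise $M=G^{\oplus m}$ with $G$ stable and exceptional, and*
$$v'-1<\phi_C(G|_C)<v<v'.$$
*Adding $G$ to $\mathcal D_2$ gives a tight decomposition in which $L_x$ is extended by $M$.*

*Proof.* Let $M^\circ$ be any head at $x$. Write the third term of (4.2) as $U[k]$, with $U$ a stable sheaf. We have $k\ge1$, because $\widehat{M^\circ}$ is nonzero and lies in degrees $\le0$. We have $k\le2$, because all cuts of $\mathcal O_x$ have phase in $[1,3]$.

By (4.1) and (4.3),
$$\operatorname{Hom}^\bullet(M^\circ,M^\circ)=\operatorname{Hom}^\bullet(\widehat{M^\circ},\mathcal O_x).$$
So $\chi(M^\circ,M^\circ)>0$ exactly when $k=1$ and $U$ is a bundle. By genericity, this condition is the same for all heads at $x$.

(1) Here $U[k]$ has phase at least $2$. This gives the first two claims, and it shows that $H^0(\widehat{M^\circ})$ is torsion for every head. If $E\in\mathcal P_1(f)$ is stable and $H^0(\widehat E)$ has positive rank, then $E$ maps nontrivially to $R_x$. It is then a quotient of some head, which is a contradiction.

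(2) Take a head $M^\circ$ filtered by a stable object $G$. Since $\widehat{M^\circ}$ is a sheaf, $\operatorname{Ext}^{\ge2}(M^\circ,M^\circ)=0$. The top nonzero group $\operatorname{Ext}^d(G,G)$ is a quotient of $\operatorname{Ext}^d(M^\circ,M^\circ)$, so $d\le1$. As $\chi(G,G)>0$, the object $G$ is exceptional and $M^\circ=G^{\oplus m}$.

Then $\operatorname{End}(G|_C)=\mathbb C$, so $\widehat G$ is a stable bundle. Its rank is $m=\dim\operatorname{Hom}(G,R_x)$. Thus $\operatorname{Hom}^\bullet(G,R_y)=\mathbb C^m$ for every $y$. Adding $G$ to $\mathcal D_2$ extends each $L_y$ by $G^{\oplus m}$ and keeps each $R_y$ in $\mathcal P(\le f)$.

By Lemma 4.1, the t-structure whose aisle is generated by $\mathcal P(>f)$ and $G$ is glued along the new decomposition. Suppose $G'\ne G$ were stable in $\mathcal P_1(f)$. Then $G'[1]$ lies in the glued heart, and so does its projection $\operatorname{Hom}^\bullet(G,G'[1])\otimes G$. This gives $\chi(G,G')\le0$, although the two classes are positively proportional.

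So no such $G'$ exists. Hence $M=M^\circ$ and the new floor is $<f$. The new decomposition is tight, and the inequalities follow from $0\to U\to\widehat G^{\oplus m}\to\mathcal O_x\to0$. ∎

**Lemma 4.5.** *In the setting of Lemma 4.4, suppose that $\mathcal D_2$ was built using only Lemma 4.3, and that the cut defined by $M$ has type (c). Then $\mathcal D_2$ can be enlarged to give a tight decomposition with $L_x=M$.*

*Proof.* By (4.4) we may work on $Y$, where $R_y=\mathcal O_y$. The support $\Gamma$ of $M$ is a fibre of a map $p\colon Y\to\mathbb P^1$. This map has a section, so $\Gamma$ is primitive. Since $\Gamma\cdot C=2$, each singular fibre consists of two distinct $(-1)$-curves.

By (4.3) and genericity, each $\mathcal O_y$ has a top factor $M_y$ of phase $f$ and class $m[M]$, for some $m\ge1$. The attached object $V$ has rank $0$ and degree $1-2m$. By Proposition 3.2, $m=1$ and $V=\mathcal O_{y'}[k]$ with $k$ odd. We have $k\ge1$, since $M_y|_C$ lies in degrees $\le0$. As its class is primitive, $M_y$ is stable.

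Suppose $k\ge3$. Minimal free complexes show that, locally along $C$,
$$M_y\cong\mathcal O_{\Gamma_1}\oplus\mathcal O_{\Gamma_2}[k-1],\qquad \Gamma_1+\Gamma_2\sim\Gamma.$$
The two curves are distinct because $\Gamma$ is primitive. By Lemma 3.1(2), $M_y$ has no further cohomology sheaves. It then splits, since $\operatorname{Ext}^k$ vanishes between sheaves on a surface. This contradicts stability.

So $k=1$, and Lemma 3.1(2) shows that $M_y$ is a pure sheaf with $c_1=\Gamma$. Being simple, it is a line bundle on the fibre through $y$. It maps nontrivially to $M_{y''}$ for every $y''\in C$ on that fibre, so it depends only on the fibre.

Using a section and the components of the singular fibres, choose a line bundle $\mathcal M$ on $Y$ that restricts to $M_y$ on the fibre through $y$, for all $y$. The projection of $\mathcal O_y$ to
$$\langle\mathcal M,\mathcal M(\Gamma)\rangle=\mathcal M\otimes p^*\mathcal D(\mathbb P^1)$$
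is $M_y$. Adding this exceptional pair to $\mathcal D_2$ gives the result. ∎

### 4.3. The filtration of the general point

Let $\sigma$ be generic, and let
$$0=L^0\to L^1\to\dots\to L^l=\mathcal O_x$$
be the HN filtration, with factors $M_1,\dots,M_l$. Put $\phi(M_0)=+\infty$.

Call $j$ *accessible* if $M_1,\dots,M_j$ have non-integral phases and none of them is wide, except that $M_1$ may be of type (c).

**Proposition 4.6.** *Let $j<l$ be accessible.*

1. *If $j\ge1$, there is a tight decomposition with $L_x=L^j$.*
2. *If $\phi(M_{j+1})\le t<\phi(M_j)$, there is a decomposition with $L_x=L^j$ and $f\le t<c$.*

*Proof.* We use induction on $j$, starting from $\mathcal D_2=0$. For (2), apply Lemma 4.3 as long as $f>t$. This terminates because the rank of $K_0(\mathcal D_2)$ grows. Part (1) follows from (2) for $j-1$, by Lemma 4.4(2) or Lemma 4.5. ∎

**Proposition 4.7.** *Let $M_a$ and $M_b$ be the first and the last wide factors. Suppose that $a<b$, and that $M_j$ has non-integral phase for $j\le a$ and for $j\ge b$. Then $l=2$ and $M_1$ has type (c).*

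*Proof.* By Proposition 4.6(2) and Lemma 4.4(1), the cut at $L^a$ is not of type (a), and it has type (c) only if $a=1$. Dually, the cut at $L^{b-1}$ is not of type (b), and it has type (c) only if $b=l$.

The map $L^a|_C\to L^{b-1}|_C$ is nonzero, because its composite with the map to $\mathcal O_x$ is nonzero. By the last sentence of Proposition 3.3, $L^{b-1}$ is therefore not of type (a). Dually, $L^a$ is not of type (b). So both have type (c), and they coincide by Lemma 3.1(3). ∎

## 5. Contraction

### 5.1. General strategy

Put
$$\mathcal S_n=\{\sigma\mid\mathcal O_x\in\mathcal P(-n,1)\},\qquad\Omega=\{\sigma\mid\mathcal O_x\text{ is stable}\}.$$
Each $\mathcal S_n$ is an open union of leaves. By Lemma 2.2 for rotations, the inclusions
$$\mathcal S_n\subset\{w<n+1\},\qquad\mathcal S_n\cap\{w<n\}\subset\{w<n\},\qquad\mathcal S_0\cap\Omega\subset\Omega$$
are homotopy equivalences.

We first reduce the width, then make $\mathcal O_x$ stable, and finally treat the remaining points. Thanks to Lemma 2.2, the first two steps only require finding one suitable point in each leaf.

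### 5.2. Reducing the width

**Proposition 5.1.** *For $n\ge1$, the inclusion $\{w<n\}\subset\{w<n+1\}$ is a homotopy equivalence.*

*Proof.* Fix a leaf in $\mathcal S_n$. If $\phi^+(\mathcal O_x)\le0$ or $\phi^-(\mathcal O_x)\ge1-n$, then $w<n$ on the whole leaf.

Otherwise, let $A$ and $B[-n]$ be the parts of $\mathcal O_x$ with phases in $(0,1)$ and $(-n,1-n)$. They are constant on the leaf. The condition $w<n$ says that $\phi^+(A)<t<\phi^-(B)$ for some $t$, so it is convex. We must show that it holds somewhere on the leaf.

Take $\sigma$ generic. If both $A$ and $B$ have a wide factor, then Proposition 4.7 shows that $A=M_1$ has type (c). So, after dualizing if necessary, $A=L^j$ with $j$ accessible.

By Proposition 4.6(2), the heart $\mathcal P(0,1]$ is glued, with $A\in\mathcal H_2$ and $B\in\mathcal H_1$. The form $\theta(E)=\operatorname{Im}Z(E_2)$ satisfies $0\le\theta\le\operatorname{Im}Z$ on the heart, so $\theta\in\Theta(\sigma)$. Along $Z+s\theta$, the phase $\phi^-(B)$ is constant and $\phi^+(A)$ tends to $0$. ∎

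**Proposition 5.2.** *Every leaf in $\mathcal S_0$ meets $\Omega$. Hence $\Omega\subset\{w<1\}$ is a homotopy equivalence.*

*Proof.* Choose a generic $\sigma$ in the leaf that minimizes the number of stable factors of $\mathcal O_x$. If $\mathcal O_x$ is semistable, it is stable, because its class is primitive. So suppose $l\ge2$.

*Step 1: two adjacent factors.* After dualizing if necessary, there is an accessible $j$ with $1\le j<l$ such that one of the following holds.

- **(A)** $M_{j+1}$ is wide.
- **(B)** $M_j=G^{\oplus m}$ and $M_{j+1}=G'^{\oplus m'}$ are not wide, and $\phi_C(G|_C)<\phi_C(G'|_C)$.

Indeed, suppose some factor is wide. If $M_1$ or $M_l$ is not wide, then (A) or its dual holds. If both are wide, then (A) holds by Proposition 4.7. If no factor is wide, Lemma 4.4(2) gives $\phi_C<1$ for the first stable factor and $\phi_C>2$ for the last. So (B) holds for some $j$.

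Put $M=M_j$ and $M'=M_{j+1}$. In all cases $M$ is a sum of copies of one stable object $G$.

Consider the generic points of the leaf for which $\mathcal O_x$ has this HN filtration and these stable factors, together with their tight decompositions with $L_x=L^j$. Among them, choose one for which $K_0(\mathcal D_2)$ has maximal rank.

Keep $\sigma_1$ fixed, and let $\sigma_{2,s}$ be the $\widetilde{GL}_2^+(\mathbb R)$-translate of $\sigma_2$ with charge $Z_2+s\operatorname{Im}Z_2$. Its non-integral phases strictly decrease with $s$. The phase of $M$ reaches $f\in(0,1)$ at some time $s_0$. By tightness, Lemma 4.2 gives a path $\sigma_s$ in the leaf for $s<s_0$.

*Step 2: the path reaches $s_0$.* We claim that, for some $\gamma>0$,
$$\operatorname{Hom}\big(\mathcal P_1(>f-\gamma),\ \mathcal P_{2,s_0}(\le f+\gamma)\big)=0.\tag{5.1}$$
Let $E_1$ and $E_2$ lie in these two categories, with $\gamma$ small. Then $\widehat E_1$ lies in degrees $\le0$. By tightness and (4.1), $\widehat E_2$ lies in degrees $\ge0$ and $H^0(\widehat E_2)$ is a bundle. So
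$$\operatorname{Hom}(E_1,E_2)=\operatorname{Hom}(H^0\widehat E_1,H^0\widehat E_2).$$
If $f>\phi(M')$, then $H^0\widehat E_1$ vanishes at $x$ for small $\gamma$. It is therefore torsion, and (5.1) follows.

Now let $f=\phi(M')$. There is an open interval of slopes such that every stable bundle $N$ with slope in it satisfies
$$\operatorname{Hom}(N,\widehat G)=0,\qquad \operatorname{Hom}(\widehat E,N)=0\ \text{ for all stable }E\subset M'.$$
In case (A), all large slopes work, by Lemma 4.4(1). In case (B), the inequalities of Lemma 4.4(2) show that $\widehat G$ and $\widehat G'$ are bundles with $\mu(\widehat G)<\mu(\widehat G')$, and we take the slopes between them.

Every other stable $E\in\mathcal P_1(\ge f)$ has $\operatorname{Hom}(E,R_x)=0$, so $H^0\widehat E$ is torsion. Every stable $E\in\mathcal P_{2,s_0}(\le f)$ other than $G$ has $\operatorname{Hom}(L_x,E)=0$, so $H^0\widehat E=0$. Hence (4.1) and Serre duality on $C$ give
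$$R(N)\in\mathcal P_1(<f),\qquad L(N)[1]\in\mathcal P_{2,s_0}(>f).$$

Fix two such bundles with $\mu(N')<\mu(N)$. For small $\gamma$ we obtain $\operatorname{Hom}(\widehat E_1,N)=0=\operatorname{Hom}(N',\widehat E_2)$. So the HN slopes of $H^0\widehat E_1$ are at least $\mu(N)$, and those of $H^0\widehat E_2$ are at most $\mu(N')$. This proves (5.1).

Since phases decrease, (5.1) also holds for all $s<s_0$. By Lemma 2.3 and (S1), the path extends to $s_0$ and a little beyond.

*Step 3: stable objects at $s_0$.* We show that the stable objects of $\sigma_1$ and $\sigma_{2,s_0}$ are $\sigma_{s_0}$-stable. For phases in $(f,f+1)$, their stable factors lie in the glued heart $\mathcal P_s(f,f+1]$ for $s$ slightly below $s_0$. The claim follows because each $\mathcal H_j$ is a Serre subcategory.

Let $A$ be $\sigma_{s_0}$-stable of phase $f$. One of $A$ and $A[1]$, call it $B$, lies in $\mathcal P_s(f,f+1]$ for a sequence $s\nearrow s_0$. At time $s_0$, the HN factors of $B_1$ and $B_2$ have phase $f$ or $f+1$. The phases of $\sigma_1$ are constant and those of $\sigma_{2,s}$ decrease, so
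$$B_1\in\mathcal P_1(f+1),\qquad B_2\in\mathcal P_{2,s_0}(f).$$
By (5.1), $B=B_1\oplus B_2$. Thus $A$ lies in $\mathcal D_1$ or in $\mathcal D_2$. Both projections are therefore exact on $\mathcal P_{s_0}(f)$, and the claim follows.

*Step 4: crossing.* Let $\sigma'$ be a generic point of the leaf very close to $\sigma_s$, for $s$ slightly larger than $s_0$.

Suppose $f>\phi(M')$. By Step 3, $\mathcal O_x$ keeps its HN filtration and its stable factors. Add to $\mathcal D_2$ the objects $G_y$ given by Lemma 4.3 for $\sigma$. For $\sigma'$, the phase of $M$ lies below those of the $G_y$ and above the new floor. So the enlarged decomposition is tight, contradicting maximality.

Suppose $f=\phi(M')$. By Step 3, (S3) and minimality, the $\sigma'$-stable factors of $\mathcal O_x$ are those for $\sigma$. Now $M'$ has larger phase than $M$. So the subquotient $L^{j+1}/L^{j-1}$ has a subobject in $\mathcal D_1$ with quotient in $\mathcal D_2$. It therefore equals $M\oplus M'$.

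The $\sigma'$-HN filtration then gives a cut of $\mathcal O_x$ whose left term is built from $L^{j-1}$ and $M'$. Its right term is built from $M$ and $\mathcal O_x/L^{j+1}$. By Proposition 3.2, the two terms are semiorthogonal. There are no maps, in any degree, from $L^{j-1}$ to the later factors, by Proposition 4.6. There are none from $M'$ to $\mathcal O_x/L^{j+1}$, by (4.3). Hence
$$\operatorname{Hom}^\bullet(\widehat{M'},\widehat M)=\operatorname{Hom}^\bullet(M',M)=0.$$

In case (B) this is false, since the two bundles have different slopes. In case (A) it is false, since $\widehat{M'}$ has a summand supported at $x$ and $\operatorname{Hom}(\widehat M,\mathcal O_x)=\operatorname{Hom}(L_x,M)^*\ne0$. ∎

### 5.3. The wall of an exceptional curve

Say that $\sigma\in\Omega$ is *normalized* if $Z(\mathcal O_x)=-1$ and $\phi(\mathcal O_x)=1$. The heart of a normalized geometric stability condition on a surface is determined by $\operatorname{Im}Z$ [D, Thm. 5.5].

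Walls attached to $(-1)$-curves have been studied in [T, TX]. We need to cross such a wall starting from an arbitrary geometric stability condition on the blow-down.

**Lemma 5.3.** *Let $X\to Y$ contract a $(-1)$-curve $\Gamma$ to a point $p$, and assume that $\operatorname{Stab}Y$ is connected. Put $G=\mathcal O_\Gamma(k)$. Suppose that $\langle G^\perp,G\rangle$ is adapted to $\sigma$, and that $\sigma_1$ is normalized and geometric under (4.4). Suppose also that $1<\phi(G)<\frac32$ and $-1<\operatorname{Re}Z(G)<0$.*

*Then $\sigma$ is joined to a geometric stability condition by a path with constant $\operatorname{Re}Z$.*

*Proof.* Put $K=\mathcal O_\Gamma(k-1)[1]$ and $\theta=\chi(G,-)$. By Lemma 4.2, $\sigma$ belongs to a family $\sigma_z$, $\operatorname{Im}z>0$, with
$$Z_z(E)=Z_1(E_1)-z\theta(E).$$
In the glued heart $\mathcal P_z(0,1]$, the object $K$ is a nonsplit extension of the simple object $\mathcal O_p\in\mathcal D(Y)$ by $G[-1]$. So $K$ is stable, with charge $z-1$. Also ${}^\perp K=G^\perp$. Duality therefore turns the family into one of the same kind, with $z$ replaced by $1-\bar z$.

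*Step 1: crossing near $z=0$.* There is a constant $\kappa$ with
$$\dim\operatorname{Ext}^1_Y(F,\mathcal O_p)\le\kappa\, m_{\sigma_1}(F)\quad\text{for all }F\in\mathcal D(Y).$$
This is clear for a stability condition whose heart has finite length and finitely many simples. Such a stability condition exists on $Y$ [M]. The bound passes to $\sigma_1$ by (S2) and connectedness; compare [I].

Let $|z|=\varepsilon\le1/(2\kappa)$, and let $E\ne G$ be stable in $\mathcal P_z(1,2]$. Write $E_2=G^{\oplus d}$. Since $G$ is not a summand of $E$,
$$d\le\dim\operatorname{Ext}^1(E_1,G)=\dim\operatorname{Ext}^1_Y(E_1,\mathcal O_p)\le\kappa\, m(E_1).$$
Also $m(E_1)\le|Z_z(E)|+d\varepsilon$, so $m(E_1)\le2|Z_z(E)|$. The support constants are therefore bounded, and the family converges to a stability condition $a$ at $z=\varepsilon$.

Let $A\ne G$ be $a$-stable of phase $1$. For $z$ near $\varepsilon$ it is $\sigma_z$-stable, and $\operatorname{Im}Z_1(A_1)=0$. If $A\in\mathcal P_z(1,2]$, then $A_1\in\mathcal P_1(2)$ and $Z_a(A)=m(A_1)-d\varepsilon>0$, which is absurd. So $0\ne A_1\in\mathcal P_1(1)$.

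Thus projection is an exact functor $\mathcal P_a(1)\to\mathcal P_1(1)$ that kills no stable object except $G$. It follows that $G$ is $a$-stable. The objects $K$ and $\mathcal O_q$, for $q\notin\Gamma$, have stable projections and no maps to or from $G$. So they are $a$-stable too.

For $q\in\Gamma$, the sheaf $\mathcal O_q$ is a nonsplit extension of $K$ by $G$. Let $a_\pm$ be the deformations of $a$ to $z=\varepsilon\pm\mathbf i\delta$, for small $\delta>0$. By (S3), $a_-$ is geometric.

Dually, after shrinking $\varepsilon$, we obtain a stability condition $b$ at $z=1-\varepsilon$, with deformations $b_\pm$, such that $b_-$ is geometric.

*Step 2: comparing $a$ and $b$.* The points $a_+$ and $b_+$ lie in one leaf, so they have the same heart. The points $a_-$ and $b_-$ have the same heart by [D, Thm. 5.5].

Let $A$ be $a$-stable of phase $1$. If $\theta(A)=0$, then $A\in\mathcal P_{a_+}(1)=\mathcal P_{b_+}(1)$. If $\theta(A)\neq0$, then $A$ lies in the heart for one sign and in the shifted heart for the other. In both cases, letting $\delta\to0$ gives $A\in\mathcal P_b(1)$. By symmetry, $\mathcal P_a(1)=\mathcal P_b(1)$.

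The same limit gives $\mathcal P_a(0,1)\subset\mathcal P_b[0,1]$. As $\mathcal P_a(0)=\mathcal P_b(0)$, it follows that $a$ and $b$ have the same heart.

*Step 3: the segment.* Fix a small $\delta$, and put $I=\operatorname{Im}Z_a=\operatorname{Im}Z_b$. For $E$ in the common heart, write $0\to E'\to E\to E''\to0$ with $E'\in\mathcal P_b(\frac12,1]$ and $E''\in\mathcal P_b(0,\frac12]$.

Let $E\in\mathcal P_a[\frac12,1]$. Then $E\in\mathcal P_{a_\pm}(>0)=\mathcal P_{b_\pm}(>0)$, so $E''$ lies in the hearts of both $b_+$ and $b_-$. Hence $\delta|\theta(E'')|\le I(E'')\le I(E)$, and
$$\operatorname{Re}Z_b(E)\le\operatorname{Re}Z_b(E'')\le\operatorname{Re}Z_a(E'')+|\theta(E'')|\le I(E)/\delta.$$
For $E\in\mathcal P_a(0,\frac12]$, the same argument with $E'$ gives $\operatorname{Re}Z_b(E)\ge-I(E)/\delta$.

So $\operatorname{Re}Z_b\in\Theta(a)$. By Lemma 2.1(2) and rescaling of real parts, the segment $z\in[\varepsilon,1-\varepsilon)$ lifts. Take $\varepsilon$ so small that the segment contains $u=-\operatorname{Re}Z(G)$. A neighbourhood of $[\varepsilon,u]$ then lifts as well.

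Above the real axis, this lift agrees with the family $\sigma_z$. Its point at $u-\mathbf i\delta$ lies in the leaf of $a_-$, so it is geometric by Lemma 2.1(1). The required path is the vertical one, $\operatorname{Re}z=u$. ∎

Put $\Omega^\circ=\{\sigma\in\Omega\mid\mathcal O_y\in\mathcal P(0,1)\text{ for all }y\in C\}$.

**Corollary 5.4.** *Assume that every proper blow-down of $X$ has connected stability space. Then every leaf that meets $\Omega^\circ$ contains a geometric point.*

*Proof.* We use induction on the Picard number. Take a generic $\sigma\in\Omega^\circ$ in the leaf. After adding a multiple of $\operatorname{Im}Z$ to $\operatorname{Re}Z$, we have $\phi(\mathcal O_x)=\frac12$.

If $\phi^+(\mathcal O_y)\le\frac12$ for all $y$, then every $\mathcal O_y$ is semistable, and hence stable by genericity. Corollary 3.5 applies.

Otherwise, apply Lemma 4.3 to $\mathcal D_2=0$. By genericity it adds a single sheaf $G$, and its proof shows that all the new $R_y$ lie in $\mathcal P(0,1)$. By induction, the leaf of $\sigma_1$ contains a geometric point, which we may take to have $\phi(\mathcal O_x)=\frac12$.

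By convexity, $\phi^+(R_y)<\phi(G)$ along the segment from $\sigma_1$ to that point. So Lemma 4.2 lets us assume that $\sigma_1$ is geometric. We also have $0<\operatorname{Im}Z(G)<\operatorname{Im}Z(\mathcal O_x)$. Now multiply $Z$ by $\mathbf i/\operatorname{Im}Z(\mathcal O_x)$ and apply Lemma 5.3. ∎

### 5.4. Main result

**Theorem 5.5.** *For every good pair $(X,C)$, the space $\operatorname{Stab}X$ is contractible.*

*Proof.* We use induction on the Picard number, so that Corollary 5.4 is available. By Lemma 2.2, applied first to leaves and then to rotations, $\Omega^\circ$ is homotopy equivalent to the geometric locus. That locus is contractible [R].

Let $\Omega_1\subset\Omega$ be the normalized locus, so that $\Omega\cong\mathbb C\times\Omega_1$. We deform $\Omega_1$ into a rotation of $\Omega^\circ$ in two moves.

*First move.* For $\sigma\in\Omega_1$, start from $\mathcal D_2=0$ and apply Lemma 4.3 until $f=1$. By the discussion preceding (4.4), $\mathcal D_2$ is generated by the top factors $G_y$ of those $\mathcal O_y$ with $\phi^+(\mathcal O_y)>1$. These are stable line bundles on disjoint $(-1)$-curves. Write
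$$Z(G_y)=-e^{\zeta_y},\qquad\phi(G_y)=1+\operatorname{Im}\zeta_y/\pi.$$
By Lemma 4.2, we may move the $\zeta_y$ freely in the upper half-plane while fixing $\sigma_1$. The resulting path lies in $\Omega_1$, and it is the lift of
$$Z+\sum_y\big(e^{\zeta_y}-e^{\zeta_y(s)}\big)\chi(G_y,-).$$
Move each $\operatorname{Im}\zeta_y$ linearly to $\min(\operatorname{Im}\zeta_y,\pi/4)$.

This depends continuously on $\sigma$. Indeed, each $G_y$ remains the top factor of $\mathcal O_y$ under small deformations. Any new $G_y$ has small $\operatorname{Im}\zeta_y$ and is not moved. The homotopy ends in
$$\Omega_2=\{\sigma\in\Omega_1\mid\phi^+(\mathcal O_y)<\tfrac32\text{ for all }y\}.$$

*Second move.* Let $\sigma\in\Omega_2$. If $\phi^-(\mathcal O_y)\ge1$, then $\mathcal O_y\in\mathcal P(1)$, because its charge is real. Dually to the first move, each other $\mathcal O_y$ has a stable bottom factor $K_y=\mathcal O_\Gamma(k-1)[1]$. Write
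$$Z(K_y)=-e^{\bar\zeta_y},\qquad\phi(K_y)=1-\operatorname{Im}\zeta_y/\pi.$$
Move each $\zeta_y$ linearly to $\min(\operatorname{Re}\zeta_y,0)+\mathbf i\min(\operatorname{Im}\zeta_y,\pi/4)$.

This is again continuous. By (S3), a factor $K_y$ that appears under a small deformation is a proper quotient of $\mathcal O_y$ in $\mathcal P(1)$, with class in a finite set. So its $\zeta_y$ is close to one of finitely many negative real numbers, and it is not moved.

At the end of this move, the points that were semistable remain so. Each of the others has bottom factor $K_y$, of phase in $[\frac34,1)$. Its charge is real, so it has a top factor $G$ of phase $>1$. By Lemma 3.1(3), $G=\mathcal O_\Gamma(k)$.

Since $\operatorname{Hom}(G,K_y[1])\ne0$, we have $\phi(G)<2$. Since $Z(G)=-1-Z(K_y)$ has negative real part, $\phi(G)<\frac32$. Thus every $\mathcal O_y$ lies in $\mathcal P(\frac12,\frac32)$.

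So the identity of $\Omega$ is homotopic to a map that factors through $\Omega^\circ$, and $\Omega$ is contractible. By Propositions 5.1 and 5.2, every set $\{w<n\}$ is contractible. These open sets exhaust the manifold $\operatorname{Stab}X$, so it is connected and all its homotopy groups vanish. Hence it is contractible. ∎

## 6. Examples

### 6.1. The plane and the quadric

On $\mathbb P^2$, the triangle $\mathcal O\to\mathcal O_x\to\mathcal I_x[1]$ is a cut of type (a), and its dual has type (b). Type (c) does not occur. Theorem 5.5 shows that the component described in [L1] is the whole space.

On $\mathbb P^1\times\mathbb P^1$, each ruling $\Gamma$ through $x$ gives cuts
$$\mathcal O_\Gamma(k)\to\mathcal O_x\to\mathcal O_\Gamma(k-1)[1]$$
of type (c). Both factors are wide, which is the situation of Proposition 4.7.

### 6.2. Blow-ups on a cubic

Let $X$ be the blow-up of $\mathbb P^2$ at $n$ very general points of a smooth cubic, and let $C$ be the strict transform of the cubic. Then $\operatorname{Pic}X\to\operatorname{Pic}C$ is injective, so no curve is disjoint from $C$. Hence $\operatorname{Stab}X$ is a contractible complex manifold of dimension $n+3$, for every $n$.

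A $(-2)$-curve is always disjoint from $C$. Surfaces containing one, such as the Hirzebruch surface $\mathbb F_2$, are therefore not covered by Theorem 5.5.
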